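\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\nr}{\mathrm{nr}}
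\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Fitt}{\mathrm{Fitt}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ver}{\mathrm{ver}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ind}{\mathrm{ind}}

\title[A main conjecture for every quotient]{An equivariant main conjecture for\\ every quotient of the Iwasawa module\\ of a totally real field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime. The equivariant Iwasawa main conjecture for totally real fields concerns a single module, the $S$-ramified Iwasawa module $X_S$. We formulate and prove a main conjecture for every quotient of $X_S$. It says that the reduced norms of the relation matrices attached to the quotient are exactly the limits of the leading terms of certain twisted $p$-adic $L$-functions. No hypothesis is made on the Galois group or on $\mu$-invariants, and the usual conjecture, without its uniqueness statement, is proven on the way. As a consequence, zeta values give all Fitting ideals of the unramified Iwasawa module of an arbitrary totally real field.
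\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime and let $K$ be a totally real number field with cyclotomic $\Z_p$-extension $K_\infty$. Consider a totally real Galois extension $\cL/K$ that contains $K_\infty$, is unramified outside a finite set of places $S$, and has a $p$-adic Lie group $\G$ as Galois group. Such extensions are called admissible. Put $\Lambda=\Z_p[[\G]]$, let $M_S$ be the maximal abelian pro-$p$ extension of $\cL$ unramified outside $S$, and put $X_S=\Gal(M_S/\cL)$. When $\G$ has dimension one, the equivariant Iwasawa main conjecture (EIMC) amounts to the following assertion: a slight enlargement of $X_S$ is presented by a square matrix over $\Lambda$ whose reduced norm is the smoothed equivariant $p$-adic $L$-function. In this article `EIMC' never includes the uniqueness statement.

The EIMC refines the main conjecture proven by Wiles \cite{Wi}. Ritter and Weiss \cite{RW11} and Kakde \cite{Ka} established it when the $\mu$-invariant of $X_S$ vanishes. Johnston and Nickel \cite[Theorems 4.15 and 4.17]{JN18} dispensed with this hypothesis for a class of extensions whose Iwasawa algebras are `hybrid'. Later \cite{JN20} they used the work of Dasgupta and Kakde \cite{DK} to treat every one-dimensional $\G$ with an abelian Sylow $p$-subgroup.

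All of these results are about the whole of $X_S$. Many of the modules of interest are proper quotients $X_M=\Gal(M/\cL)$, where $\cL\subseteq M\subseteq M_S$. The most important is the unramified Iwasawa module $X_{\ur}$, for which the $p$-adic $L$-function gives only an upper bound. For abelian $\G$, Greither, Kataoka and Kurihara \cite{GKK} computed the Fitting ideal of the $p$-ramified quotient. Over real abelian fields one can study $X_\ur$ by means of circular units, as in the work of Thaine \cite{Th} and Ohshita \cite{Oh}, but there are no circular units over a general totally real field.

The main result of this article (Theorems \ref{thm:main} and \ref{thm:higher}) is an exact main conjecture for every $X_M$, valid for every admissible extension. On the analytic side, we twist by a character $\psi$ of order $p^n$ that is totally ramified at $r$ primes outside $S$. The equivariant $p$-adic $L$-function then becomes a polynomial in $\epsilon=s-1$, where $s$ generates the cyclic group cut out by $\psi$. Its \emph{leading term} $\delta_\psi$ is the coefficient of $\epsilon^{r\chi(1)}$ in the component of each irreducible character $\chi$ of $\G$. Let $\Theta^i(M)$ be the set of limits of $\delta_\psi$ as $n\to\infty$, where the $r$ primes split in ever larger layers of $\cL$, and all but $i$ of them split in ever larger layers of $M$. On the algebraic side, $\cF^i_S(M)$ is the set of reduced norms of square matrices that contain the local relations at $S$ and in which all but $i$ rows are relations for a slight enlargement of $X_M$ (Definition \ref{def:fitting}). We prove that
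\[
\Theta^i(M)=\cF^i_S(M)\qquad\text{for every $M$ and every $i\geq0$.}
\]
This is an equality of sets, and not only of the ideals that they generate. As a step in the proof we obtain the EIMC for all one-dimensional admissible extensions (Theorem \ref{thm:EIMC}).

For example, let $\cL=K_\infty$, let $\gamma$ be a suitable topological generator of $\G$, and let $S$ consist of the places above $p$ and $\infty$. If $M$ is the maximal unramified abelian pro-$p$ extension of $K_\infty$, then $\Theta^i(M)$ generates the ideal
\[
(\gamma-1)\,\mathcal{E}_S\cdot\Fitt^i_\Lambda(X_\ur).
\]
Here $\mathcal{E}_S$ is an explicit product of trivial zeros, equal to $1$ unless some $p$-adic completion of $K$ contains $\zeta_p$. This gives a necessary and sufficient condition for Greenberg's conjecture that involves no units (Corollary \ref{cor:greenberg}).

The idea that $L$-values of auxiliary extensions determine higher Fitting ideals goes back to Kolyvagin and Rubin and was developed by Kurihara \cite{Ku03,Ku12}, whose work is the closest to ours. He treated certain odd abelian components of class groups, under hypotheses that include $\mu=0$. See also \cite{MR}, and \cite{PY} for recent work on higher Fitting ideals. The sets $\cF^i_S(M)$ are modelled on the non-commutative Fitting invariants of Nickel \cite{Ni} and of Burns and Sano \cite{BS}.

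The central ingredient of the proof is Theorem \ref{thm:realise}. It says that, up to stabilisation, every matrix satisfying three necessary conditions is a limit of linking matrices of auxiliary primes. The passage to the limit follows Taylor and Wiles \cite{TW}; compare also the horizontal theory of \cite{KN,Kum}. The density argument is of the kind introduced by Khare, Larsen and Ramakrishna \cite{KLR}, and the formula for the leading term is analogous to Levine's factorisation of the Conway polynomial \cite{Le}. To prove the EIMC we use the abelian case from \cite{JN20}, together with the congruences and the inductive strategy of \cite{RW11}. The auxiliary primes allow us to cancel a determinant from these congruences even if $\mu>0$. We do not prove that $\mu=0$, and we do not address uniqueness, for which see \cite{RW26}.

The article is arranged as follows. In \S\ref{sec:matrices} we define the algebraic side and put its matrices into a normal form. In \S\ref{sec:characters} we realise these matrices by auxiliary characters. In \S\ref{sec:EIMC} we prove the EIMC, and in \S\ref{sec:main} the main result and its consequences. Until \S\ref{subsec:higher}, the group $\G$ is one-dimensional.

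\subsection*{Notation and conventions}
Modules are left modules unless stated otherwise. A system of generators of a module is written as a column $z$, and a relation is a row $x$ with $xz=0$. A \emph{quadratic presentation} is a square matrix whose rows form a basis of the relations among some system of generators. Frobenius elements are arithmetic, and densities are Dirichlet densities.

\medskip
\begin{tabular}{ll}
$G_F$ & the absolute Galois group of a field $F$\\
$G_S$ & the Galois group of the maximal $S$-ramified extension of $K$\\
$\Lambda(\mathfrak{G})$, $I(\mathfrak{G})$ & the ring $\Z_p[[\mathfrak{G}]]$ and its augmentation ideal\\
$\zeta(\cQ)$ & the centre of a ring $\cQ$\\
$\nr$ & the reduced norm\\
$1_m$, $\one$ & the identity matrix of size $m$, and a column of ones
\end{tabular}

\section{Relation matrices over Iwasawa algebras}\label{sec:matrices}

\subsection{Background material}
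Let $\cL/K$ be admissible and one-dimensional, so that $H=\Gal(\cL/K_\infty)$ is finite. Let $S$ be a finite set of places containing the archimedean and the ramified places. The topological generators of the complements of $H$ in $\G$ form a non-empty open set. We can therefore fix a prime $\ft\notin S$ and a Frobenius element $\phi_\ft\in G_K$ whose image $\gamma\in\G$ generates a complement $\Gamma\simeq\Z_p$. Fix an open subgroup $\Gamma_0\leq\Gamma$ that is central in $\G$, and put
\[
\Lambda=\Lambda(\G),\qquad I=I(\G),\qquad R=\Lambda(\Gamma_0)=\Z_p[[T]].
\]
Let $\cQ=\cQ(\G)$ be the total ring of fractions of $\Lambda$, and let $\Lambda_\bullet$ be the localisation of $\Lambda$ at $R\setminus pR$. The ring $\Lambda$ is semiperfect. Hence finitely generated stably free modules are free, and $\Lambda^\times\to K_1(\Lambda)$ is surjective.

Let $\fC$ be the integral closure of $R$ in $\zeta(\cQ)$; it is a compact ring. The reduced norm of a generic matrix over $\Lambda$ is integral, so $\nr:M_k(\Lambda)\to\fC$ is a polynomial over $\fC$ in the coordinates with respect to an $R$-basis. In particular it is continuous, and it extends to a continuous map $M_k(\Lambda[[\epsilon]])\to\fC[[\epsilon]]$.

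\subsection{The modules $Z_M$}\label{subsec:Z}
For a continuous homomorphism of profinite groups $\mathfrak{G}\to\G$, put
\[
Y(\mathfrak{G})=\Lambda\widehat{\otimes}_{\Lambda(\mathfrak{G})}I(\mathfrak{G}),\qquad d\sigma=1\otimes(\sigma-1).
\]
Then $d(\sigma\sigma')=d\sigma+\sigma\,d\sigma'$. For a finite $\Lambda$-module $N$, composition with $d$ identifies $\Hom_\Lambda(Y(\mathfrak{G}),N)$ with the group of cocycles $\mathfrak{G}\to N$.

Suppose that $\mathrm{cd}_p\,\mathfrak{G}\leq2$ and that $H_2(\ker(\mathfrak{G}\to\G),\Z_p)=0$. Then a projective resolution of $I(\mathfrak{G})$ of length one remains exact after tensoring with $\Lambda$. Thus $Y(\mathfrak{G})$ has projective dimension at most one, and there is a functorial isomorphism
\begin{equation}\label{eq:ext}
\Ext^1_\Lambda(Y(\mathfrak{G}),N)\simeq H^2(\mathfrak{G},N).
\end{equation}
This applies to $G_S$ by the weak Leopoldt theorem \cite[(10.3.25)]{NSW}. It also applies to the decomposition group $G_v\leq G_K$ at a finite place $v$, since there the kernel has $p$-cohomological dimension at most one. In both cases $Y(\mathfrak{G})$ is finitely generated.

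From now on $M$ denotes a Galois extension of $K$ with $\cL\subseteq M\subseteq M_S$. The modules $X_M=\Gal(M/\cL)$ are precisely the quotients of $X_S$. There is an exact sequence $0\to X_M\to Y(\Gal(M/K))\to I\to0$, whose first map is $d$ (see \cite[\S5.6]{NSW}). We put
\[
Z_M=Y(\Gal(M/K))/\Lambda\,d\phi_\ft .
\]
Since $\gamma-1$ is not a zero divisor, $\Lambda\,d\phi_\ft$ is free and we have an exact sequence
\begin{equation}\label{eq:XZ}
0\longrightarrow X_M\longrightarrow Z_M\longrightarrow\Lambda/\Lambda(\gamma-1)\longrightarrow\Z_p\longrightarrow0.
\end{equation}
For $M=M_S$ we write $Z_S$. Note that $Y(\Gal(M_S/K))=Y(G_S)$.

\begin{lemma}\label{lem:free}
The relations among any $m$ generators of $Z_S$ form a free $\Lambda$-module of rank $m$.
\end{lemma}

\begin{proof}
The module $Y(G_S)$ has no non-zero finite submodule. The same therefore holds for $X_S$ and, by \eqref{eq:XZ}, for $Z_S$. So the module of relations is free over $R$. It has finite projective dimension over $\Lambda$, and $\Ext^j_\Lambda(-,\Lambda)\simeq\Ext^j_R(-,R)$, so it is projective. Now $Z_S$ is $R$-torsion by \cite{Iw}, and $\partial:K_1(\cQ)\to K_0(\Lambda,\cQ)$ is surjective \cite[(4.2)]{JN18}. Hence the class of $Z_S$ in $K_0(\Lambda)$ vanishes, and the module of relations is stably free of rank $m$.
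\end{proof}

\subsection{Local relations}
Fix a decomposition group $G_v$ for each finite $v\in S$, and put $Y_\loc=\bigoplus_vY(G_v)$. As $Y_\loc$ has projective dimension at most one, we can fix an $a\times b$ matrix $D$ and an exact sequence
\[
0\longrightarrow\Lambda^a\xrightarrow{\ D\ }\Lambda^b\longrightarrow Y_\loc\oplus P\longrightarrow0
\]
with $P$ projective. The images of the standard basis under $\Lambda^b\to Y_\loc\to Z_M$ will be called the \emph{local elements} of $Z_M$. The rows of $D$ are relations among them. By \eqref{eq:ext} we have
\begin{equation}\label{eq:localH2}
N^a/DN^b\simeq\textstyle\bigoplus_vH^2(G_v,N).
\end{equation}
Fix generators $z=(z_1,\dots,z_m)^t$ of $Z_S$, with $m>b$, such that $z_1,\dots,z_b$ are the local elements.

\begin{lemma}\label{lem:A}
There is a quadratic presentation $A$ of $Z_S$ on the generators $z$ whose first $a$ rows are $(D\ \ 0)$.
\end{lemma}

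\begin{proof}
Let $\mathcal{R}$ be the module of relations. The rows $(D\ \ 0)$ define a map $\Lambda^a\to\mathcal{R}$, and by Lemma \ref{lem:free} it suffices to show that this map is split injective. Let $N$ be a finite $\Lambda$-module. Complex conjugation acts as $-1$ on $\Hom(N,\mu_{p^\infty})$, so $H^2(G_S,N)\to\bigoplus_vH^2(G_v,N)$ is surjective by Poitou--Tate duality. The map $\Ext^1(Z_S,N)\to\Ext^1(Y(G_S),N)$ is also surjective. Hence $\Hom(\mathcal{R},N)$ surjects onto $N^a/DN^b$. Its image in $N^a$ contains $DN^b$, and so equals $N^a$. By compactness the same holds for $N=\Lambda$.
\end{proof}

We fix such a matrix $A$. Since $a\leq b<m$, we remain free to multiply its last row by a unit of $\Lambda$.

\subsection{Fitting sets and bordered matrices}

\begin{definition}\label{def:fitting}
Let $i\geq0$. The \emph{Fitting set} $\cF^i_S(M)\subseteq\fC$ consists of the elements $\nr(B)$, where $B$ is a square matrix over $\Lambda$, of any size, for which there is a system $w$ of generators of $Z_M\oplus\Z_p$ such that:
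\begin{itemize}
\item[(F1)] all entries of $Bw$ lie in $X_M\oplus0$, and at most $i$ of them are non-zero;
\item[(F2)] $w_1,\dots,w_b$ project to the local elements of $Z_M$, and the first $a$ rows of $B$ are $(D\ \ 0)$.
\end{itemize}
\end{definition}

\begin{remark}
Suppose that no completion of $\cL$ at a finite place above $S$ contains $\zeta_p$. Then $Y_\loc$ is projective by \eqref{eq:ext} and local duality, so we may take $a=0$. If in addition $\G$ is abelian, then $\cF^0_S(M)$ generates the ideal $\Fitt^0_\Lambda(Z_M\oplus\Z_p)=I\cdot\Fitt^0_\Lambda(Z_M)$. The summand $\Z_p$ and condition (F2) reflect the pole and the trivial zeros of $p$-adic $L$-functions. Neither can be omitted from the main result (Remark \ref{rmk:necessary}).
\end{remark}

\begin{definition}
A \emph{bordered matrix of width $r\geq1$} is a matrix
\[
B=\begin{pmatrix}A&y\\x&c\end{pmatrix}\in M_{m+r}(\Lambda)
\]
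with the following properties:
\begin{itemize}
\item[(B1)] the entries of $xz$ lie in $X_S$;
\item[(B2)] the first $a$ entries of each column of $y$ form an element of $D\Lambda^b$;
\item[(B3)] there is a column $\bv\in\Z_p^m$ such that $A\bv+y\one$ and $x\bv+c\one$ have entries in $I$.
\end{itemize}
\end{definition}

\begin{prop}\label{prop:normal}
Every element of $\cF^i_S(M)$ is the reduced norm of a bordered matrix such that at most $i$ entries of $xz$ have non-zero image in $X_M$.
\end{prop}

\begin{proof}
Let $(B,w)$ be as in Definition \ref{def:fitting}. The following two moves preserve $\nr(B)$, (F1) and (F2). We may append a generator $tw$, for any row $t$, and replace $B$ by $\left(\begin{smallmatrix}B&0\\-t&1\end{smallmatrix}\right)$. We may also add to some $w_j$ with $j>b$ a combination of the other generators, and apply the inverse column operation to $B$. The second move changes only those rows whose $j$th entry is non-zero.

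First append the generators $(z_j,0)$ for $b<j\leq m$, and the generator $(0,1)$. Let $w'$ be the column formed by $w_1,\dots,w_b$ and the $(z_j,0)$. Next, for each row $A_j$ of $A$ with $j>a$, append the generator $-A_jw'$, which lies in $0\oplus\Z_p$. The rows added in this second step, together with the first $a$ rows, have the matrix $A$ in the columns belonging to $w'$.

Now subtract combinations of $w'$ from the original generators $w_j$ with $j>b$, so that they lie in $0\oplus\Z_p$. Then add multiples of the generator $(0,1)$ until every generator outside $w'$ equals $(0,1)$. The block $A$ is not affected. After permuting rows and columns we obtain a bordered matrix of the required kind, with $\bv$ the $\Z_p$-component of $w'$. If the permutations have multiplied the reduced norm by $\nr(-1)$, we change the sign of the last row.
\end{proof}

We shall have no control over the self-linking numbers of primes. The next lemma compensates for this.

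\begin{lemma}\label{lem:diagonal}
Let $B$ be a bordered matrix of width $r$ and let $\kappa_0,\dots,\kappa_r\in\Lambda$. Then there is a bordered matrix $B'$ of width $3r$, with the same $\bv$ and the same reduced norm, such that $x'$ and $y'$ are $x$ and $y$ extended by zeros and the diagonal of $c'$ is $(\kappa_1,\dots,\kappa_r,\kappa_0,\dots,\kappa_0)$.
\end{lemma}

\begin{proof}
For each $k$ insert two rows and two columns, so that $c_{kk}$ is replaced by
\[
\begin{pmatrix}
\kappa_k&c_{kk}-\kappa_k&0\\
-\kappa_0-1&\kappa_0&1\\
1-\kappa_0-\kappa_0^2&\kappa_0^2-1&\kappa_0
\end{pmatrix},
\]
all other new entries being zero. The row sums of this block are $c_{kk},0,0$, so (B3) is preserved. Adding the new columns to the old ones gives a block triangular matrix. Its diagonal blocks are $B$ and $r$ copies of
$\left(\begin{smallmatrix}\kappa_0&1\\ \kappa_0^2-1&\kappa_0\end{smallmatrix}\right)
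=\left(\begin{smallmatrix}1&0\\ \kappa_0&1\end{smallmatrix}\right)
\left(\begin{smallmatrix}1&-\kappa_0\\0&1\end{smallmatrix}\right)
\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$,
which has reduced norm $1$. Finally, move the new rows and columns to the end.
\end{proof}

\section{Auxiliary characters}\label{sec:characters}

\subsection{Linking matrices}
Let $Q=\{\fq_1,\dots,\fq_r\}$ be a set of primes outside $S\cup\{\ft\}$ with norms $q_k\equiv1\bmod p$. In a decomposition group at $\fq_k$ choose a Frobenius element $\phi_k$ and an element $\tau_k$ that generates the maximal pro-$p$ quotient of inertia. By \cite[(11.3.5)]{NSW} and \eqref{eq:XZ} there is an exact sequence
\begin{equation}\label{eq:SQ}
0\longrightarrow\bigoplus_{k=1}^r\Lambda/\Lambda(\phi_k-q_k)\longrightarrow Z_{S\cup Q}\longrightarrow Z_S\longrightarrow0,
\end{equation}
in which the $k$th generator maps to $d\tau_k$. Write $d\tau$ and $d\phi$ for the columns $(d\tau_k)$ and $(d\phi_k)$. For any lift $\tilde z$ of $z$ to $Z_{S\cup Q}$ there are thus matrices $x,y,c$ over $\Lambda$ with
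\begin{equation}\label{eq:linking}
A\tilde z+y\,d\tau=0,\qquad x\tilde z+c\,d\tau=d\phi.
\end{equation}
Replacing $\tilde z$ by $\tilde z+t\,d\tau$ replaces $y$ by $y-At$ and $c$ by $c-xt$. If the local elements are lifted by means of the map $Y_\loc\to Z_{S\cup Q}$, then the first $a$ rows of $y$ can be taken to be zero.

\begin{definition}
An \emph{auxiliary character of level $n$ and width $r\geq1$} is a continuous homomorphism $\psi:G_K\to\Z/p^n$ with $\psi(\phi_\ft)=0$ that is totally ramified at a set $Q$ of $r$ primes outside $S\cup\{\ft\}$ and unramified outside $S\cup Q$. A \emph{linking matrix} of $\psi$ is a matrix $\left(\begin{smallmatrix}A&y\\x&c\end{smallmatrix}\right)$ obtained from \eqref{eq:linking}, for choices with $\psi(\tau_k)=1$ and $\psi(\phi_k)=0$.

A sequence of auxiliary characters is \emph{degenerating} if the width is constant, the level tends to infinity, and each $\phi_k$ tends to $1$ in $\G$.
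\end{definition}

Let $K_\psi$ be the field cut out by $\psi$, let $\Delta=\Gal(K_\psi/K)$, and let $s\in\Delta$ be the element with $\psi(s)=1$. Total ramification at $Q$ shows that $q_k\equiv1\bmod p^n$ and that $\cL K_\psi/K$ is admissible with group $\G\times\Delta$. We write $Z_\psi$ for the module $Z_{S\cup Q}$ attached to this extension. Put $\epsilon=s-1$. Then
\[
\Lambda[\Delta]=\Lambda[[\epsilon]]/((1+\epsilon)^{p^n}-1),\qquad Z_\psi/\epsilon Z_\psi=Z_{S\cup Q}.
\]
Along a degenerating sequence, we say that elements of the rings $\Lambda[\Delta]$ converge to an element of the compact ring $\Lambda[[\epsilon]]$ if their lifts do. This is independent of the lifts, because $(1+\epsilon)^{p^n}-1\to0$. We use the same convention for other compact coefficient rings.

\begin{prop}\label{prop:degenerate}
Consider a degenerating sequence of width $r$ with linking matrices that converge to $B$. There are quadratic presentations $B_\psi$ of the modules $Z_\psi$ with the following properties.
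\begin{enumerate}
\item[(i)] The constant term of $\nr(B_\psi)$ is $\nr(A)\prod_k\nr(1-q_k^{-1}\phi_k)$.
\item[(ii)] Along a subsequence, $B_\psi$ converges to $\left(\begin{smallmatrix}1_m&0\\0&\epsilon1_r\end{smallmatrix}\right)\widehat B$, where $\widehat B\in M_{m+r}(\Lambda[[\epsilon]])$ has constant term $B$.
\end{enumerate}
\end{prop}

\begin{proof}
Lift $\tilde z$ to a column $\hat z$ in $Z_\psi$. By Nakayama's lemma $\hat z$ and $d\tau$ generate $Z_\psi$. So we can alter $A,y,x,c$ by multiples of $\epsilon$ to obtain equations $\hat A\hat z+\hat y\,d\tau=0$ and $\hat x\hat z+\hat c\,d\tau=d\phi$ in $Z_\psi$. The tame relation $\phi_k\tau_k=\tau_k^{q_k}\phi_k$ holds in the Galois group used to define $Z_\psi$. Applying $d$ and using $s^{q_k}=s$ gives
\[
\epsilon\,d\phi_k+h_k\,d\tau_k=0,\qquad\text{where } h_k=1+s+\dots+s^{q_k-1}-\phi_k.
\]
Put $h=\mathrm{diag}(h_k)$ and $q=\mathrm{diag}(q_k)$. Then the rows of
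\[
B_\psi=\begin{pmatrix}\hat A&\hat y\\q^{-1}\epsilon\hat x&q^{-1}(\epsilon\hat c+h)\end{pmatrix}
\]
are relations. By \eqref{eq:SQ} their constant terms generate the module $\mathcal{R}$ of relations for $Z_{S\cup Q}$. Let $\mathcal{R}_\psi$ be the module of relations for $Z_\psi$. By Lemma \ref{lem:free} the surjection $\mathcal{R}_\psi/\epsilon\mathcal{R}_\psi\to\mathcal{R}$ is a map between free modules of equal rank, and so is bijective. Hence the rows of $B_\psi$ form a basis of $\mathcal{R}_\psi$.

Claim (i) is now clear. Claim (ii) follows by compactness, since $q_k\to1$ and $h_k\to0$.
\end{proof}

\subsection{The distribution of linking numbers}\label{subsec:distribution}
Let $\fa_n$ be the ideal of $\Lambda$ generated by $p^n$ and $(1+T)^{p^n}-1$, and let $L_n$ be the fixed field of $\Gamma_0^{p^n}$. Let $\Omega$ be the maximal totally real extension of $K$ unramified outside $S$. Write $\Omega$ as an increasing union of finite Galois extensions $\Omega_n\supseteq L_n$ of $K$, chosen so that $d:G_K\to Z_S/\fa_nZ_S$ factors through $\Gal(\Omega_n/K)$. In this subsection $n$ is fixed, and we put
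\[
N=\Lambda/\fa_n=(\Z/p^n)[\Gal(L_n/K)],\qquad F=L_n(\mu_{p^n}).
\]

Let $\mathbb{P}$ be the set of primes $\fQ$ of $F$ above primes $\fq\notin S\cup\{\ft\}$ that split completely in $F/K$. It has density one. For each $\fQ\in\mathbb{P}$ fix elements $\phi_\fQ,\tau_\fQ\in G_F$ as above. We normalise $\tau_\fQ$ so that it multiplies a $p^n$th root of a uniformiser by a primitive root of unity $\zeta_{p^n}$ that is independent of $\fQ$.

Let $W\subset\mathbb{P}$ be a finite set of primes above distinct primes of $K$. Fix a matrix $x_W$ such that $x_Wz=(d\phi_{\mathfrak{W}})_{\mathfrak{W}\in W}$ in $Z_S$. Define the right $N$-module
\[
E_W=N^{m+|W|}\Big/\begin{pmatrix}A\\x_W\end{pmatrix}N^m,
\]
and let $E_W^0$ be the kernel of the projection of $E_W$ onto $N^a/DN^b$. Suppose that $\fQ\in\mathbb{P}$ is not conjugate to a member of $W$. In $Z_{S\cup\{\fq\}}$ write $A\tilde z+y\,d\tau_\fQ=0$ and $x_W\tilde z+c\,d\tau_\fQ=(d\phi_{\mathfrak{W}})$. By the remarks after \eqref{eq:linking}, the class $[\fQ]_W$ of $\binom{y}{c}$ in $E_W$ is independent of $\tilde z$ and lies in $E_W^0$.

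\begin{lemma}\label{lem:frobenian}
There is a continuous homomorphism $\theta_W:G_F\to E_W^0$ such that $\theta_W(\phi_\fQ)=[\fQ]_W$ for all but finitely many $\fQ\in\mathbb{P}$. Its restriction to $G_{FF'}$ is surjective for every totally real Galois extension $F'/K$.
\end{lemma}

\begin{proof}
Put $N^*=\Hom(N,\mu_{p^n})$, and let $\Sigma$ consist of $\ft$ and the primes of $K$ below $W$. Let $\Sel\subseteq H^1(G_S,N)$ be the group of classes that are trivial at $\Sigma$. The dual Selmer group $\Sel^*\subseteq H^1(G_{S\cup\Sigma},N^*)$ consists of the classes that are trivial at $S$. Define
\[
\ev:G_F\longrightarrow\Hom(\Sel^*,\mu_{p^n}),\qquad\ev(\sigma)(\alpha)=\alpha(\sigma)(1).
\]
The target is a right $N$-module, with $(\ev(\sigma)t)(\alpha)=\alpha(\sigma)(t)$.

Suppose that $\alpha$ is killed by $\ev(G_{FF'})$. Conjugating by $G_K$ shows that $\alpha$ vanishes on $G_{FF'}$. But complex conjugation is central in $\Gal(FF'/K)$ and acts as $-1$ on $N^*$, so $H^1(\Gal(FF'/K),N^*)=0$ and $\alpha=0$. Thus $\ev$ is surjective on $G_{FF'}$.

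Let $\fQ_1,\dots,\fQ_k\in\mathbb{P}$ lie above a set $Q$ of $k$ primes outside $\Sigma$, and let $t_1,\dots,t_k\in N$. We claim that the following are equivalent:
\begin{enumerate}
\item[(a)] $\sum_j[\fQ_j]_W\,t_j=0$;
\item[(b)] some cocycle $G_{S\cup Q}\to N$ maps each $\tau_{\fQ_j}$ to $t_j$ and vanishes on $\phi_\ft$ and on all $\phi_{\mathfrak{W}}$;
\item[(c)] $\sum_j\ev(\phi_{\fQ_j})\,t_j=0$.
\end{enumerate}
Cocycles that vanish on $\phi_\ft$ are the same as homomorphisms $Z_{S\cup Q}\to N$, so (a) and (b) are equivalent by \eqref{eq:SQ}. Since coboundaries vanish on $G_F$, condition (b) says that some class in $H^1(G_{S\cup Q},N)$ is trivial at $\Sigma$ and has ramified parts $t_j$. By Poitou--Tate duality \cite[Theorem 2.3.4]{MR} this holds if and only if $(t_j)$ is orthogonal to $\Sel^*$. With our normalisation of $\tau_\fQ$, the local pairing of $t_j$ with $\alpha$ is $\alpha(\phi_{\fQ_j})(t_j)$, under an isomorphism $\mu_{p^n}\simeq\Z/p^n$ that is independent of $j$. This proves the claim.

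By the Chebotarev density theorem we can choose the $\fQ_j$ so that the $\ev(\phi_{\fQ_j})$ generate $\Hom(\Sel^*,\mu_{p^n})$. Applying the claim to these primes and one further prime, we obtain an injection $\iota:\Hom(\Sel^*,\mu_{p^n})\to E^0_W$ with $\iota(\ev(\phi_\fQ))=[\fQ]_W$ for almost all $\fQ$. We put $\theta_W=\iota\circ\ev$. It remains to show that $|\Sel^*|=|E_W^0|$.

The kernel of $N^m\to N^{m+|W|}$ is the group of cocycles on $G_S$ that vanish on $\phi_\ft$ and on all $\phi_{\mathfrak{W}}$. It is an extension of $\Sel$ by $N^\Gamma/N^\G$. Using the Greenberg--Wiles formula \cite[(8.7.9)]{NSW} and $H^0(K,N^*)=0$, we find
\[
|E_W|=|N|^{|W|}\,|\Sel|\,\frac{|N^\Gamma|}{|N^\G|}=|\Sel^*|\prod_{v\in S}\frac{|H^1(K_v,N)|}{|H^0(K_v,N)|}.
\]
The real places contribute $|N|^{-[K:\Q]}$ to the product. By the local Euler characteristic formula, the finite places contribute $|N|^{[K:\Q]}\prod_v|H^2(G_v,N)|$. So the product equals $|N^a/DN^b|$ by \eqref{eq:localH2}, as required.
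\end{proof}

Fix a non-zero $f\in R$ that annihilates $Z_S$, independently of $n$, and put $A^*=fA^{-1}\in M_m(\Lambda)$. For $\fQ'\in\mathbb{P}$ define a homomorphism $\ell_{\fQ'}:Z_{S\cup\{\fq'\}}\to N$ as follows: write $f\xi=t\,d\tau_{\fQ'}$ and let $\ell_{\fQ'}(\xi)$ be the class of $t$. This is well defined by \eqref{eq:SQ}. For $\fQ,\fQ'\in\mathbb{P}$, possibly equal, put
\[
\lk(\fQ,\fQ')=\ell_{\fQ'}(d\phi_\fQ).
\]
If $A\tilde z+y'\,d\tau_{\fQ'}=0$ and $x\tilde z+c\,d\tau_{\fQ'}=d\phi_\fQ$, then $f\tilde z=-A^*y'\,d\tau_{\fQ'}$, and so
\begin{equation}\label{eq:lk}
\lk(\fQ,\fQ')=fc-xA^*y'.
\end{equation}

A \emph{datum} is a triple $(\sigma,x,y)$, where $\sigma\in G_{\cL(\zeta_p)}$, the row $x\in\Lambda^m$ satisfies $xz=d\sigma$, and the column $y\in\Lambda^m$ satisfies (B2). We say that $\fQ$ \emph{matches} this datum if $\phi_\fQ=\sigma$ on $\Omega_n$ and $[\fQ]_\emptyset$ is the class of $y$. In that case $d\phi_\fQ\equiv xz$ modulo $\fa_nZ_S$. If moreover $\fQ'$ matches $(\sigma',x',y')$, then \eqref{eq:lk} gives
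\begin{equation}\label{eq:coset}
\lk(\fQ,\fQ')\in fN-xA^*y'.
\end{equation}

\begin{lemma}\label{lem:density}
Let $(\sigma,x,y)$ and $(\sigma',x',y')$ be data.
\begin{enumerate}
\item[(i)] The primes that match $(\sigma,x,y)$ have positive density.
\item[(ii)] Let $\mathbb{P}_0$ be a set of such primes of positive upper density, and let $c,c'\in\Lambda$. Then for all but finitely many $\fQ'$ matching $(\sigma',x',y')$, the set of $\fQ\in\mathbb{P}_0$ with
\[
\lk(\fQ,\fQ')=fc-xA^*y'\quad\text{and}\quad\lk(\fQ',\fQ)=fc'-x'A^*y
\]
has positive upper density.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma \ref{lem:frobenian} with $W=\emptyset$ and $F'=\Omega_n$.

Suppose that (ii) fails. Then for every $k$ there is a set $W=\{\fQ'_1,\dots,\fQ'_k\}$ of exceptional primes above distinct primes of $K$. Consider the homomorphism
\[
G_F\longrightarrow\Gal(\Omega_n/K)\times N^k\times E^0_W,\qquad g\longmapsto\bigl(g|_{\Omega_n},\,(\ell_{\fQ'_j}(dg))_j,\,\theta_W(g)\bigr).
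\]
The first two components are trivial on $G_{FF'}$ for some totally real Galois extension $F'/K$. So the image contains $1\times0\times E_W^0$ by Lemma \ref{lem:frobenian}. For $g\in G_K$, the element $g\tau_{\fQ'_j}g^{-1}$ has trivial first component, and its second component is $gf$ in the $j$th place and zero elsewhere. Hence the image contains $1\times(fN)^k\times E_W^0$.

By \eqref{eq:lk} the numbers $\lk(\fQ'_j,\fQ)$ are functions of $[\fQ]_W$. Translating this class by $\binom{0}{t}$, with $t\in N^k$, translates them by $ft$ and does not change the image in $E_\emptyset$. So, by the Chebotarev density theorem, as $\fQ$ runs over the primes matching $(\sigma,x,y)$ the $2k$ numbers $\lk(\fQ,\fQ'_j)$ and $\lk(\fQ'_j,\fQ)$ are jointly equidistributed in the cosets of $fN$ given by \eqref{eq:coset}.

Outside a set of density zero, the primes of $\mathbb{P}_0$ avoid the prescribed pair of values for every $j$. The upper density of $\mathbb{P}_0$ is therefore at most $(1-|fN|^{-2})^k$. This is a contradiction for large $k$.
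\end{proof}

\subsection{Realising bordered matrices}
The degree $[\cL(\zeta_p):\cL]$ is prime to $p$, so $G_{\cL(\zeta_p)}$ surjects onto $X_S$. Hence elements $\sigma_k$ as in the next theorem always exist. We write $x_k$ for the rows of $x$ and $y_k$ for the columns of $y$.

\begin{theorem}\label{thm:realise}
Let $B$ be a bordered matrix of width $r$. For $k\leq r$ choose $\sigma_k\in G_{\cL(\zeta_p)}$ with $d\sigma_k=x_kz$, and put $\sigma_k=1$ for $r<k\leq3r$. Then there is a degenerating sequence of width $3r$ such that $\phi_k\to\sigma_k$ in $\Gal(\Omega/K)$ for all $k$, and with linking matrices that converge to a matrix of reduced norm $\nr(B)$.
\end{theorem}

\begin{proof}
Extend $x$ and $y$ by $x_k=0$ and $y_k=0$ for $r<k\leq3r$, and fix $n$. By Lemma \ref{lem:density}(i), \eqref{eq:coset} and the pigeonhole principle, for each $k$ there is an element $\kappa_k\in\Lambda$ and a set $\mathbb{P}_k$ of positive upper density whose members match $(\sigma_k,x_k,y_k)$ and satisfy $\lk(\fQ,\fQ)=f\kappa_k-x_kA^*y_k$. We make the same choice for all $k>r$. Lemma \ref{lem:diagonal} gives a bordered matrix $B'=\left(\begin{smallmatrix}A&y\\x&c'\end{smallmatrix}\right)$, depending on $n$, with $c'_{kk}=\kappa_k$ and $\nr(B')=\nr(B)$.

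We now choose $\fQ_k\in\mathbb{P}_k$, above distinct primes of $K$, such that
\begin{equation}\label{eq:target}
\lk(\fQ_j,\fQ_k)=fc'_{jk}-x_jA^*y_k\qquad\text{for all } j,k.
\end{equation}
By Lemma \ref{lem:density}(ii) there is a prime $\fQ_1\in\mathbb{P}_1$ such that, for each $k>1$, the members of $\mathbb{P}_k$ that satisfy the two equations involving $\fQ_1$ have positive upper density. Replace each $\mathbb{P}_k$ by this subset, remove the conjugates of $\fQ_1$, and continue in the same way with $\fQ_2,\fQ_3,\dots$.

Let $Q$ be the set of primes of $K$ below the $\fQ_k$. Since the $\fQ_k$ match their data, we can solve \eqref{eq:linking} with a lift $\tilde z$ and matrices $x^{(n)},y^{(n)},c^{(n)}$ such that $x^{(n)}\equiv x$ and $y^{(n)}\equiv y$ modulo $\fa_n$. Projecting to each $Z_{S\cup\{\fq_k\}}$ and comparing \eqref{eq:lk} with \eqref{eq:target}, we see that $fc^{(n)}\equiv fc'$ modulo $\fa_n$.

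By (B3) and \eqref{eq:SQ} there is a homomorphism from $Z_{S\cup Q}$ to the trivial module $\Z/p^n$ with $\tilde z\mapsto\bv$ and $d\tau\mapsto\one$. Its composite with $d$ is an auxiliary character $\psi$ of level $n$ with $\psi(\tau_k)=1$.

Now let $n$ tend to infinity along a subsequence on which $c^{(n)}$ and $c'$ converge. The two limits agree, because $f$ is not a zero divisor. The column $(\psi(\phi_k))$ is the augmentation of $x^{(n)}\bv+c^{(n)}\one$ modulo $p^n$. By (B3) for $B'$, it is therefore represented by integers $j_k$ that tend to zero in $\Z_p$. Replace $\phi_k$ by $\tau_k^{-j_k}\phi_k$. This subtracts $j_k$ from $c^{(n)}_{kk}$, does not change $\phi_k$ on $\Omega$, and yields a linking matrix of $\psi$. These linking matrices have the same limit as the matrices $B'$, and the theorem follows from the continuity of $\nr$.
\end{proof}

\section{The equivariant Iwasawa main conjecture}\label{sec:EIMC}

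\subsection{Formulation and known results}
Let $\Phi_S=\Phi_S(\cL/K)\in\zeta(\cQ)^\times$ be the equivariant $p$-adic $L$-function of \cite[\S4.3]{JN18}, whose components are the $S$-truncated $p$-adic Artin $L$-functions. The EIMC \cite[Conjecture 4.4]{JN18} asserts that some $\zeta_S\in K_1(\cQ)$ satisfies $\nr(\zeta_S)=\Phi_S$ and $\partial(\zeta_S)=-[C_S^\bullet]$. Here $C^\bullet_S$ may be taken to be the complex $Y(G_S)\to\Lambda$ of Ritter and Weiss \cite{RW04}, placed in degrees $-1$ and $0$. Thus $-[C_S^\bullet]=[Z_S]-[\Lambda/\Lambda(\gamma-1)]$, and the EIMC holds if and only if the element
\[
u=\nr(\gamma-1)\,\Phi_S/\nr(A)
\]
lies in $\nr(\Lambda^\times)$. Any quadratic presentation of $Z_S$ can replace $A$ in this criterion.

For an auxiliary character $\psi$ put
\[
\Phi_\psi=\nr(\gamma-1)\,\Phi_{S\cup Q}(\cL K_\psi/K)\in\zeta(\cQ)[\Delta].
\]
The constant term of $\Phi_{S\cup Q}(\cL K_\psi/K)$ is $\Phi_{S\cup Q}(\cL/K)=\Phi_S\prod_k\nr(1-q_k^{-1}\phi_k)$. So for $B_\psi$ as in Proposition \ref{prop:degenerate},
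\begin{equation}\label{eq:upsi}
u_\psi=\Phi_\psi/\nr(B_\psi)\quad\text{has constant term } u.
\end{equation}

For $\xi\in\zeta(\cQ)^\times$ and an open subgroup $V\leq\G$, let $\xi_V\in\cQ(V^\ab)^\times$ be the image of $\xi$ under the restriction and quotient maps of \cite[\S4.6]{JN18}. Viewed as functions on characters, these elements satisfy $\xi_V(\eta)=\xi(\ind^\G_V\eta)$. In particular $\xi_V$ is compatible with conjugation, and for abelian $V_1\leq V$ the element $\xi_{V_1}$ is the norm of $\xi_V$ when $V$ is abelian too. If $B\in M_k(\Lambda)$ is invertible over $\cQ$, then $\nr(B)_V$ is the determinant of $B$ on the free $\Lambda(V^\ab)$-module $\Lambda(V^\ab)\otimes_{\Lambda(V)}\Lambda^k$. The element $(\Phi_S)_V$ is the Deligne--Ribet pseudomeasure \cite{DR} of $\cL^{[V,V]}/\cL^V$.

The group $\G$ is \emph{$p$-elementary} if $\G=C'\times\mathcal{P}$, where $C'$ is finite cyclic of order prime to $p$ and $\mathcal{P}$ is pro-$p$. We use the following two results of Johnston and Nickel, neither of which assumes $\mu=0$. The first is \cite[Theorem 1.1]{JN20}. The second is the reduction step from which \cite[Corollary 1.2]{JN20} is deduced.

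\begin{theorem}[\cite{JN20}]\label{thm:JN}
\textup{(i)} The EIMC holds if $\G$ is abelian.

\textup{(ii)} The EIMC holds for $\cL/K$ if it holds for every intermediate admissible extension with $p$-elementary Galois group.
\end{theorem}

Part (i) and the functoriality of $\Phi_S$ and $[C_S^\bullet]$ \cite[Proposition 4.14]{JN18} give
\begin{equation}\label{eq:unit}
u_V\in\Lambda(V^\ab)^\times\qquad\text{for every open } V\leq\G.
\end{equation}

\subsection{Congruences}
In this subsection $\G$ is $p$-elementary, and $V\unlhd U$ are subgroups that contain the centre of $\G$. Thus $U/V$ is a finite $p$-group, which acts on $V^\ab$ by conjugation. We write $\tr$ for the sum over this action.

The set $\mathcal{B}=\{h\gamma^j: h\in H,\ 0\leq j<[\Gamma:\Gamma_0]\}$ is an $R$-basis of $\Lambda$, stable under conjugation and under multiplication by $H$. The image of $\mathcal{B}\cap V$ is an $R$-basis of $\Lambda(V^\ab)$ that is permuted by $U/V$. An invariant element is a trace if and only if each of its coefficients is divisible by the order of the corresponding stabiliser. Hence $\mathfrak{I}=\tr\,\Lambda(V^\ab)$ is closed and
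\begin{equation}\label{eq:trace}
\Lambda(V^\ab)\cap\tr\,\Lambda_\bullet(V^\ab)=\mathfrak{I}.
\end{equation}
The analogous statement holds for $\Lambda_\bullet(V^\ab)$ inside its $p$-adic completion.

For $V\leq W\leq U$ let $\ver_W:\Lambda_\bullet(W^\ab)\to\Lambda_\bullet(V^\ab)$ be the ring homomorphism induced by the transfer. Let $\mathfrak{m}$ be the M\"obius function of the lattice of subgroups of $U/V$, so that $\mathfrak{m}(1)=1$. The next theorem is \cite[Propositions 5 and 6]{RW11}, applied to the group $U/[V,V]$. The proofs of those propositions do not use $\mu=0$.

\begin{theorem}[Ritter--Weiss]\label{thm:RW}
Let $\xi=\Phi_S$, or let $\xi\in\nr(K_1(\Lambda_\bullet))$. Then $\xi_W\in\Lambda_\bullet(W^\ab)$ for $V\leq W\leq U$, and
\begin{equation}\label{eq:MW}
\sum_{V\leq W\leq U}\mathfrak{m}(W/V)\,\ver_W(\xi_W)\in\tr\,\Lambda_\bullet(V^\ab).
\end{equation}
\end{theorem}

\begin{lemma}\label{lem:MW}
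The congruence \eqref{eq:MW} also holds for $\xi=\nr(B)/\nr(\gamma-1)$, where $B$ is any square matrix over $\Lambda$ that is invertible over $\cQ$.
\end{lemma}

\begin{proof}
Modulo $p$, the matrix $B$ is an endomorphism of a finite-dimensional vector space over $\mathbb{F}_p((T))$, and so has finitely many eigenvalues. Hence $B+T^j$ is invertible over $\Lambda_\bullet$ for all large $j$. The element $\gamma-1$ divides $T$ and is therefore a unit of $\Lambda_\bullet$. So \eqref{eq:MW} holds with $B+T^j$ in place of $B$. Multiply by a fixed element of $R\setminus pR$ that clears the denominators of all $\ver_W(\nr(\gamma-1)_W)^{-1}$. By \eqref{eq:trace} the resulting sums lie in the closed set $\mathfrak{I}$, and we can let $j$ tend to infinity.
\end{proof}

The following proposition is the point at which auxiliary primes take the place of the $\mu=0$ hypothesis.

\begin{prop}\label{prop:cancel}
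Let $C$ be a central subgroup of $\G$ of order $p$. Suppose that $u$ maps to $1$ in $\cQ(\G/C)$, and that the EIMC holds for $\cL^CK_\psi/K$ for every auxiliary character $\psi$. Then $u_V-1\in\mathfrak{I}$.
\end{prop}

\begin{proof}
Only finitely many finite places of $\cL$ lie above $S$. So \eqref{eq:localH2}, Shapiro's lemma and local duality show that $\Lambda^a/D\Lambda^b$ is finitely generated over $\Z_p$. It is thus annihilated by some $\varsigma\in TR$ with $\varsigma\notin pR$. By \eqref{eq:XZ} we have $TZ_S\subseteq X_S$. Hence
\[
B=\begin{pmatrix}A&\varsigma1_m\\ \varsigma1_m&0\end{pmatrix}
\]
is a bordered matrix, with $\bv=0$. It is invertible over $\Lambda_\bullet$. Take the sequence attached to $B$ by Theorem \ref{thm:realise}, and let $B_\psi$ be as in Proposition \ref{prop:degenerate}.

By hypothesis there is a unit $\beta\in\Lambda[\Delta]^\times$ such that $u'=u_\psi/\nr(\beta)$ is $1$ modulo $C$. By \eqref{eq:upsi} the constant term of $\beta$ has reduced norm $1$ modulo $C$. After dividing $\beta$ by its constant term we may therefore assume that $u'$ has constant term $u$.

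We work with the group $\G\times\Delta$ and abbreviate the subscript $W\times\Delta$ to $W$. By \eqref{eq:unit} each $u'_W$ is a unit of $\Lambda(W^\ab)[\Delta]$, and it is $1$ modulo $C$. The transfer raises central elements to the power $[W:V]$, so $\ver_W(u'_W)=1$ for $W\neq V$. Now \eqref{eq:MW} holds for $\xi=\nr(\beta)\nr(B_\psi)/\nr(\gamma-1)$ by Lemma \ref{lem:MW}, and it holds for $u'\xi=\Phi_{S\cup Q}(\cL K_\psi/K)$ by Theorem \ref{thm:RW}. In the difference of the two sums only the term $W=V$ survives. Removing the invariant units $\nr(\beta)_V$ and $\nr(\gamma-1)_V$, and using \eqref{eq:trace}, we obtain
\[
(u'_V-1)\,\nr(B_\psi)_V\in\mathfrak{I}[\Delta].
\]

Pass to the limit along a subsequence. Then $u'_V$ tends to a power series with constant term $u_V$. By Proposition \ref{prop:degenerate}(ii), the determinant $\nr(B_\psi)_V$ tends to $\epsilon^{3m[\G:V]}$ times a power series with constant term $\nr(B)_V$. The coefficient of $\epsilon^{3m[\G:V]}$ in the product gives $(u_V-1)\,\nr(B)_V\in\mathfrak{I}$. Since $\nr(B)_V$ is an invariant unit of $\Lambda_\bullet(V^\ab)$, the result follows from \eqref{eq:trace}.
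\end{proof}

\subsection{The EIMC in dimension one}

\begin{theorem}\label{thm:EIMC}
The EIMC holds for every admissible one-dimensional $p$-adic Lie extension. Equivalently, $A$ can be chosen so that $\nr(A)=\nr(\gamma-1)\Phi_S$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:JN} we may assume that $\G=C'\times\mathcal{P}$ is $p$-elementary and non-abelian. We use induction on the order of $[\G,\G]$, over all such extensions. The group $\mathcal{P}$ is nilpotent. Take a non-central element $g_0$ of its second centre and an element $g_1$ that does not commute with $g_0$. After replacing $g_0$ by a power, the central element $\nu=g_1g_0g_1^{-1}g_0^{-1}$ has order $p$. Put $C=\langle\nu\rangle$.

By induction the EIMC holds for $\cL^C/K$ and for all $\cL^CK_\psi/K$. After multiplying the last row of $A$ by a unit, we may assume that $u$ is $1$ modulo $C$. Thus Proposition \ref{prop:cancel} applies. All subgroups $V$ below contain the centre of $\G$, and they satisfy $u_V\in1+(\nu-1)\Lambda(V^\ab)$.

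\emph{Step 1: we arrange that $\log u_V=0$ for all abelian $V$.}
We have $(\nu-1)^p\in p(\nu-1)\Z_p[C]$. Hence $(\nu-1)^k/k!\in(\nu-1)\Z_p[C]$ for all $k\geq1$, and the logarithm converges $p$-adically on $1+(\nu-1)\Lambda$, with values in $(\nu-1)\Lambda$.

For $g\in\mathcal{B}$ let $V_g$ be the abelian group generated by $g$ and the centre of $\G$. Define $\lambda_g\in R[1/p]$ by requiring that $[\G:V_g]\lambda_g$ is the coefficient of $g$ in $\log u_{V_g}$. Then $\lambda_g$ depends only on the conjugacy class of $g$, so $\lambda=\sum_{g\in\mathcal{B}}\lambda_gg$ is central. If $V\geq V_g$ is abelian, then $\log u_{V_g}$ is the trace of $\log u_V$ from $\Lambda(V)$ to $\Lambda(V_g)$. It follows that for every abelian $V$,
\begin{equation}\label{eq:log}
\log u_V=[\G:V]\sum_{g\in\mathcal{B}\cap V}\lambda_gg=\Tr_V(\lambda).
\end{equation}
Here $\Tr_V$ is the trace of right multiplication on the free $\Lambda(V)$-module $\Lambda$. It factors through the quotient $\Lambda_\natural$ of $\Lambda$ by the span of all additive commutators. This quotient is free over $R$ on the conjugacy classes in $\mathcal{B}$.

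Apply Proposition \ref{prop:cancel} with $V=V_g$ and with $U$ the centraliser of $g$. Then $\tr$ is multiplication by $[U:V]$. Since $\Lambda(V/C)$ has no $p$-torsion, we find that $u_V-1$ lies in $[U:V](\nu-1)\Lambda(V)$, and hence so does $\log u_V$. Therefore $[\G:U]\lambda_g\in R$. The class of $g$ has $[\G:U]$ elements, so the image of $\lambda$ in $\Lambda_\natural[1/p]$ lies in $\Lambda_\natural$.

By \eqref{eq:log} the element $\lambda$ is killed by $1+\nu+\dots+\nu^{p-1}$. As $C$ permutes the basis of $\Lambda_\natural$, the image of $\lambda$ is the class of $(\nu-1)\eta$ for some $\eta\in\Lambda$. Since $\nu g_0$ is conjugate to $g_0$, we can change $\eta$ by any element of $\Z_p[C']g_0$. So we may assume that $\eta$ lies in the kernel of $\Lambda\to\Z_p[C']$ and is thus topologically nilpotent. Then $\beta=\exp((\nu-1)\eta)$ converges in $1+(\nu-1)\Lambda$, and for abelian $V$ we have
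\[
\log\nr(\beta)_V=\Tr_V((\nu-1)\eta)=\Tr_V(\lambda)=\log u_V.
\]
Multiply the last row of $A$ by $\beta$. The new element $u$ is still $1$ modulo $C$, and $\log u_V=0$ for all abelian $V$.

\emph{Step 2: now $u=1$.}
For abelian $V$ we have $u_V^p\in1+p\Lambda(V)$, where the logarithm is injective; so $u_V^p=1$. Apply Artin's induction theorem to the quotient of $\G$ by its centre. It shows that a fixed multiple of each character of $\G$ is an integral combination of characters induced from abelian subgroups $V$. Hence $u$ has finite order.

Now let $V$ be arbitrary. If $\nu\in[V,V]$ then $u_V=1$. Otherwise $V\neq\G$, and we can choose $U$ containing $V$ as a normal subgroup of index $p$. Write $\Z_p[C']$ as a product of unramified discrete valuation rings $\mathcal{O}$. By the theorem of Higman and Wall \cite[Theorem 7.3]{Ol}, a torsion unit in the group ring over $\mathcal{O}$ of a finite abelian $p$-group is a root of unity times a group element. Since $u_V$ is $1$ modulo $C$, each of its components is therefore a power $\nu^k$. By Proposition \ref{prop:cancel}, the element $\nu^k-1$ is a trace, so its coefficient at the identity is divisible by $p$. This forces $\nu^k=1$.

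Thus $u_V=1$ for all $V$. As $\G$ is nilpotent, each of its irreducible characters is induced from a linear character of some $V$. Hence $u=1$.
\end{proof}

\section{The main conjecture for quotients}\label{sec:main}

\subsection{Leading terms}
Let $\psi$ be an auxiliary character of level $n$ and width $r$. By Theorem \ref{thm:EIMC} we have $\Phi_\psi\in\fC[\Delta]$. We write it as a polynomial in $\epsilon$ of degree less than $p^n$.

\begin{definition}\label{def:theta}
Consider a simple component of $\cQ$, of dimension $\chi(1)^2$ over its centre. The \emph{leading term} $\delta_\psi\in\fC$ is defined in this component to be the coefficient of $\epsilon^{r\chi(1)}$ in $\Phi_\psi$.

For $i\geq0$ let $\Theta^i(M)\subseteq\fC$ be the set of limits of $\delta_\psi$ along those degenerating sequences for which the primes can be numbered so that $\phi_k\to1$ in $\Gal(M/K)$ for all $k>i$.
\end{definition}

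\begin{theorem}\label{thm:main}
Let $\cL/K$ be an admissible one-dimensional $p$-adic Lie extension, and let $M/K$ be Galois with $\cL\subseteq M\subseteq M_S$. Then $\Theta^i(M)=\cF^i_S(M)$ for every $i\geq0$.
\end{theorem}

\begin{remark}
The definition of $\Theta^i(M)$ involves only $L$-values and the sets of primes that split in the finite layers of $\cL$ and $M$. In particular, $\cF^i_S(M)$ is independent of the choice of $D$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $A$ as in Theorem \ref{thm:EIMC}, so that $u=1$. Consider a degenerating sequence of width $r$ with linking matrices that converge to $B$. By Theorem \ref{thm:EIMC} for $\cL K_\psi/K$ and by \eqref{eq:upsi}, we have $\Phi_\psi=u_\psi\,\nr(B_\psi)$, where $u_\psi\in\fC[\Delta]$ has constant term $1$. By Proposition \ref{prop:degenerate}(ii), along a subsequence $\Phi_\psi$ tends to $\nr(\epsilon)^r$ times a power series with constant term $\nr(B)$. The components of $\nr(\epsilon)$ are the powers $\epsilon^{\chi(1)}$. Since this argument applies to every subsequence, we conclude that
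\begin{equation}\label{eq:leading}
\lim\delta_\psi=\nr(B).
\end{equation}

Let $\delta\in\cF^i_S(M)$. By Proposition \ref{prop:normal} it is the reduced norm of a bordered matrix for which at most $i$ of the elements $\sigma_k$ are non-trivial on $M$. Theorem \ref{thm:realise} and \eqref{eq:leading} show that $\delta\in\Theta^i(M)$.

Conversely, let $\delta=\lim\delta_\psi\in\Theta^i(M)$. For each $\psi$ choose a linking matrix in which the first $a$ rows of $y$ vanish. View $\psi$ as a homomorphism $Z_{S\cup Q}\to\Z/p^n$, and let $\bv\in\Z_p^m$ lift $\psi(\tilde z)$. By \eqref{eq:linking} the columns $A\bv+y\one$ and $x\bv+c\one$ vanish modulo $I+p^n\Lambda$. Pass to a subsequence on which the linking matrices, the columns $\bv$ and the elements $\phi_k\in\Gal(M_S/K)$ converge. Denote the limits by $B$, $\bv$ and $\sigma_k$.

Then $\sigma_k\in X_S$ and $x_kz=d\sigma_k$, and $\sigma_k$ is trivial on $M$ for $k>i$. So $B$ satisfies (F1) and (F2) for the generators $(z_j,\bv_j)$, $1\leq j\leq m$, followed by $r$ copies of $(0,1)$. By \eqref{eq:leading} we have $\delta=\nr(B)\in\cF^i_S(M)$.
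\end{proof}

Away from the pole and the trivial zeros, the theorem computes the non-commutative Fitting invariant of $X_M$ itself. For a central idempotent $e\in\Lambda$ and a finitely generated $e\Lambda$-module $X$, let $\cF(X)$ be the set of reduced norms of square matrices over $e\Lambda$ whose rows are relations among some system of generators of $X$. This set is stable under multiplication by $\nr(K_1(e\Lambda))$.

\begin{corollary}\label{cor:block}
Suppose that $e\Z_p=0$, and that $H^2(G_v,N)=0$ for all finite $v\in S$ and all finite $e\Lambda$-modules $N$. Then $e\,\Theta^0(M)=\nr(\gamma-1)\,\cF(eX_M)$.
\end{corollary}

\begin{proof}
By \eqref{eq:localH2} the map $eD$ is split injective, so it becomes $(1_a\ \ 0)$ after a change of basis. Condition (F2) can then be achieved, for any relation matrix of $eZ_M$, by appending generators. Appending generators also lets us choose the components at $e$ and $1-e$ independently. Hence $e\,\cF^0_S(M)=\cF(eZ_M)$.

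Put $Y=eY(\Gal(M/K))$. Since $eI=e\Lambda$, we have $Y\simeq eX_M\oplus e\Lambda$, and $e\,d\phi_\ft$ has second component $e(\gamma-1)$. A relation matrix for $eX_M$ gives one for $eZ_M$ if we append the generator $(0,e)$ and a row that represents $e\,d\phi_\ft$. This multiplies the reduced norm by $\nr(\gamma-1)$.

Conversely, take a relation matrix for $eZ_M$. Lift the generators to $Y$, append the generator $e\,d\phi_\ft$, extend the rows to relations in $Y$, and append the row $(0,\dots,0,e)$. After an invertible change of generators, the last one has second component $e$ and the others generate $eX_M$. The last column is then $(0,\dots,0,e(\gamma-1))^t$, and the complementary block is a relation matrix for $eX_M$.
\end{proof}

\subsection{The unramified Iwasawa module}
In this subsection $\cL=K_\infty$, so that $\Lambda=\Z_p[[\Gamma]]$ and $Z_M=X_M$. If we write $\Phi_\psi=\sum_{j=0}^{p^n-1}\Phi_{\psi,j}s^j$, then $\delta_\psi=\sum_j\binom{j}{r}\Phi_{\psi,j}$.

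Let $S'$ be the set of finite $v\in S$ with $\zeta_p\in K_v$. For $v\in S'$ let $\gamma_v$ generate $\Gal(K_v(\mu_{p^\infty})/K_v)\leq\Gamma$, and put $\mathcal{E}_v=\gamma_v-\chi_{\mathrm{cyc}}(\gamma_v)$, where $\chi_{\mathrm{cyc}}$ is the cyclotomic character. Put $\mathcal{E}_S=\prod_{v\in S'}\mathcal{E}_v$. By the structure of local Iwasawa modules (see \cite{Iw} or \cite[\S11.2]{NSW}), the module $Y_\loc$ is the direct sum of a free module and $\bigoplus_{v\in S'}\Lambda/(\mathcal{E}_v)$. The torsion summands are induced from copies of $\Z_p(1)$ that lie in the local inertia groups. Let $\overline{X}_M$ be the quotient of $X_M$ by their images.

\begin{corollary}\label{cor:cyclotomic}
The ideal generated by $\Theta^i(M)$ is $(\gamma-1)\,\mathcal{E}_S\cdot\Fitt^i_\Lambda(\overline{X}_M)$.
\end{corollary}

\begin{proof}
Take $a=|S'|$ and $D=(\mathrm{diag}(\mathcal{E}_v)\ \ 0)$, and let $(B,w)$ be as in Definition \ref{def:fitting}. Each $\mathcal{E}_v$ has non-zero augmentation, so $w_1,\dots,w_a$ have trivial $\Z_p$-component. We have $\det B=\mathcal{E}_S\det B'$, where $B'$ is obtained by deleting the first $a$ rows and columns. The rows of $B'$ are relations for $X'\oplus\Z_p$, where $X'$ is a quotient of $\overline{X}_M$ by at most $i$ elements. Hence
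\[
\det B'\in(\gamma-1)\Fitt^0_\Lambda(X')\subseteq(\gamma-1)\Fitt^i_\Lambda(\overline{X}_M).
\]

For the converse we may assume that $m\geq a+i$. The ideal $\Fitt^i_\Lambda(\overline{X}_M)$ is generated by the determinants of matrices formed from $i$ standard basis vectors and $m-a-i$ relations among the images of $z_{a+1},\dots,z_m$. Extend these relations to relations among $z_1,\dots,z_m$ in $X_M$. Then add the rows $(D\ \ 0)$, and the generator $(0,1)$ with the relation $\gamma-1$. The resulting matrix satisfies (F1) and (F2), and the determinant has been multiplied by $(\gamma-1)\mathcal{E}_S$.
\end{proof}

\begin{remark}\label{rmk:necessary}
For $M=\cL$ the ideal is generated by $(\gamma-1)\mathcal{E}_S$, although $Z_M=0$. So Theorem \ref{thm:main} would be false without the summand $\Z_p$. If $S'\neq\emptyset$, it would also be false without (F2).
\end{remark}

Let $M_\ur$ be the maximal unramified abelian pro-$p$ extension of $K_\infty$, with Galois group $X_\ur$. The condition that $\phi_k\to1$ in $\Gal(M_\ur/K)$ has an elementary meaning. For each finite layer of $K_\infty/K$, the prime $\fq_k$ must eventually split completely in that layer, into primes whose ideal classes have order prime to $p$.

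\begin{corollary}\label{cor:greenberg}
Let $K$ be any totally real number field, and let $S$ consist of the places above $p$ and $\infty$. Then $\Fitt^i_\Lambda(X_\ur)$ is generated by the elements $\delta/((\gamma-1)\mathcal{E}_S)$ with $\delta\in\Theta^i(M_\ur)$. For $i=0$, their greatest common divisor generates the characteristic ideal of $X_\ur$. In particular, Greenberg's conjecture that $X_\ur$ is finite holds for $K$ and $p$ if and only if they have no common prime factor.
\end{corollary}

\begin{proof}
Inertia groups are trivial in $X_\ur$, so $\overline{X}_{M_\ur}=X_\ur$ and Corollary \ref{cor:cyclotomic} applies. The characteristic ideal is the smallest principal ideal that contains $\Fitt^0_\Lambda(X_\ur)$.
\end{proof}

\begin{example}
Suppose that $p$ is unramified in $K$, and let $S$ be as in Corollary \ref{cor:greenberg}. Let $M$ be the compositum of $K_\infty$ and the Hilbert $p$-class field of $K$. Then $\mathcal{E}_S=1$, and $X_M$ is the $p$-class group of $K$. So the augmentations of the elements $\delta/(\gamma-1)$ with $\delta\in\Theta^i(M)$ generate the $i$th Fitting ideal of this group over $\Z_p$. For $i=0$ this is a formula for the $p$-part of the class number in which no regulator occurs.
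\end{example}

\subsection{Extensions of higher dimension}\label{subsec:higher}
Now let $\cL/K$ be admissible of any dimension. It is the union of a chain of one-dimensional admissible extensions $\cL_j/K$, with groups $\G_j$ and rings $\fC_j$. Choose $\ft$ so that $\gamma$ generates a complement of $\Gal(\cL/K_\infty)$; this is again a non-empty open condition. Put $\fC=\varprojlim\fC_j$. As $\cQ(\G_j)$ is a direct factor of $\cQ(\G_{j+1})$, the reduced norms and the leading terms for the $\cL_j$ define maps $\nr:M_k(\Lambda)\to\fC$ and elements $\delta_\psi\in\fC$. The constructions of $Z_M$ and $D$, and Definitions \ref{def:fitting} and \ref{def:theta}, apply without change. The $\mathfrak{M}_H(G)$-conjecture, which is needed for the usual formulation (see \cite[\S4.8]{JN18}), plays no role.

\begin{theorem}\label{thm:higher}
The equality $\Theta^i(M)=\cF^i_S(M)$ holds for every admissible $p$-adic Lie extension $\cL/K$, every $M$ and every $i\geq0$.
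\end{theorem}

\begin{proof}
The resolutions of \S\ref{subsec:Z} remain exact over $\Lambda(\G_j)$. So the images of $D$ and $z$ are permissible choices for $\cL_j$. For each $j$, consider the matrices over $\Lambda(\G_j)$ that satisfy both Lemma \ref{lem:A} and Theorem \ref{thm:EIMC}. They form a non-empty compact set, and these sets form an inverse system. Let $A$ be an element of the limit. Its rows are relations among the generators $z$, and its first $a$ rows are $(D\ \ 0)$. The proof of Proposition \ref{prop:normal} uses nothing more.

The kernel of $Z_{S\cup Q}\to Z_S$ is still generated by the $d\tau_k$. So linking matrices exist over $\Lambda$, and they map to linking matrices for each $\cL_j$. Hence \eqref{eq:leading} holds, and the inclusion $\Theta^i(M)\subseteq\cF^i_S(M)$ follows as before.

Conversely, let $B$ be a bordered matrix of width $r$ as in Proposition \ref{prop:normal}, and choose the elements $\sigma_k\in G_{\cL(\zeta_p)}$. Apply Theorem \ref{thm:realise} to the image of $B$ over $\Lambda(\G_j)$. This gives a sequence of width $3r$ along which $\delta_\psi\to\nr(B)$ in $\fC_j$ and $\phi_k\to\sigma_k$ in $\Gal(\Omega/K)$. The width does not depend on $j$, and $\Omega$ contains $M_S$. A diagonal sequence therefore shows that $\nr(B)\in\Theta^i(M)$.
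\end{proof}

\end{document}
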